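\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CC}{\mathbf C}
\newcommand{\RR}{\mathbf R}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\kk}{\mathfrak k}
\newcommand{\ii}{\mathfrak i}
\newcommand{\zz}{\mathfrak z}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}

\title{Local homogeneity of holomorphic Riemannian metrics holds exactly up to dimension $4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We prove that on a compact complex manifold of dimension at most $4$ with a holomorphic Riemannian metric, every holomorphic geometric structure of affine type is locally homogeneous. In each dimension $n\geq5$ we construct a compact manifold with a holomorphic Riemannian metric that is not locally homogeneous. If the metric is replaced by a holomorphic connection and a volume form, local homogeneity holds exactly up to dimension $3$.

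\section{Introduction}

A \emph{holomorphic Riemannian metric} on a complex manifold $M$ is a holomorphic field $g$ of nondegenerate quadratic forms on $TM$. The flat model is $dz_1^2+\dots+dz_n^2$. Such a metric has a holomorphic Levi-Civita connection. On an unramified cover of degree at most two it also has a \emph{volume form}, by which we mean a nowhere vanishing holomorphic form of top degree.

Compact examples are rare. The K\"ahler ones are finite quotients of tori \cite{IKO}, and so are those of dimension $2$ \cite{D2}. In dimension $3$ there are also non-K\"ahler parallelizable manifolds and the deformations found by Ghys \cite{Gh}. Dumitrescu \cite{D3} proved that on a compact threefold with a holomorphic Riemannian metric, every holomorphic geometric structure of affine type is \emph{locally homogeneous}: its local automorphisms act transitively. Dumitrescu and Zeghib \cite{DZ} deduced that a finite cover of the threefold has a metric of constant curvature.

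Biswas and Dumitrescu conjectured that holomorphic Riemannian metrics on compact manifolds are locally homogeneous in all dimensions, and proved that the fundamental group is always infinite \cite[Conjecture 1.1]{BD1}; see also \cite{BD2}. We determine the dimensions in which the conjecture is true.

\begin{theorem}\label{main}
(i) Let $M$ be a compact connected complex manifold of dimension at most $4$ with a holomorphic Riemannian metric. Then every holomorphic geometric structure of affine type on $M$ is locally homogeneous. In particular, so is the metric.

(ii) For every $n\geq5$ there is a compact connected complex $n$-manifold with a holomorphic Riemannian metric that is not locally homogeneous. This metric is a deformation of a flat one.
\end{theorem}

A broader conjecture \cite[Conjecture 1.2]{BD1} predicts that structures of affine type are locally homogeneous as soon as the canonical bundle is trivial. It is known for K\"ahler manifolds \cite{D1}, for Vaisman manifolds \cite{BD3}, and in some other cases listed in \cite{BD1}. Our next result disproves it. It also shows that the theorem of \cite{D3} needs much less than a metric.

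\begin{theorem}\label{conn}
(i) On a compact connected complex manifold of dimension at most $3$ with a holomorphic affine connection and a volume form, every holomorphic geometric structure of affine type is locally homogeneous.

(ii) This fails in every dimension $n\geq4$, even for flat connections with parallel volume.
\end{theorem}

These results belong to Gromov's theory of rigid geometric structures \cite{Gr}, which describes the orbits of local Killing fields on a dense open set. For example, on a manifold without nonconstant meromorphic functions, a holomorphic rigid structure is locally homogeneous on a dense open set \cite{D1}. In dimension $3$, the complement of the open orbit is eliminated in \cite{D3} by studying each possible isotropy. We eliminate singular orbits in all dimensions.

\begin{theorem}\label{fib}
Let $M$ be a compact connected complex manifold with a holomorphic affine connection $\nabla$, a volume form $\Omega$ and a holomorphic geometric structure $\psi$ of affine type. The orbits of the local Killing fields of $(\nabla,\Omega,\psi)$ are the leaves of a nonsingular holomorphic foliation, with compact leaves and finite holonomy. The leaf space is a compact Moishezon orbifold.

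In particular, $(\nabla,\Omega,\psi)$ is locally homogeneous if it is so on some nonempty open set, or if $M$ has algebraic dimension zero.
\end{theorem}

As in \cite{D3}, local homogeneity yields a classification when there is no isotropy.

\begin{corollary}\label{cor}
Let $M$ be as in Theorem \ref{main}(i) or Theorem \ref{conn}(i). Suppose that $M$ carries a structure of affine type such that, at some point, no nonzero local Killing field vanishes. Then a finite unramified cover of $M$ is the quotient of a complex Lie group by a cocompact lattice.
\end{corollary}

We do not address the completeness questions of \cite{D3,DZ}.

The proof of Theorem \ref{fib} follows the volume form of an orbit into the cohomology of the Killing algebra. For compact locally homogeneous manifolds this idea goes back to Goldman--Hirsch \cite{GH}, Kobayashi--Ono \cite{KO} and Benoist--Labourie \cite{BL}; see also Morita \cite{Mo}. What we add is that the class remains nonzero for a holomorphic volume form on an orbit not yet known to be compact, and that it controls the volumes of degenerating orbits. The extension of forms by integrability, and the use of tensors with zeros to detect inhomogeneity, are inspired by \cite{D2,D3}.

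Section 2 contains the counterexamples. Section 3 sets up the Killing algebra and proves the corollary. Theorem \ref{fib} is proved in Section 4, Theorem \ref{main}(i) in Section 5, and Theorem \ref{conn}(i) in Section 6.

\section{Examples}

On a compact parallelizable manifold all holomorphic tensors have constant coefficients in a global frame, so they are locally homogeneous. We build a flat manifold on which a theta function becomes a holomorphic $1$-form with zeros. The construction combines the groups that define Kodaira surfaces and Nakamura's solvmanifolds \cite{Na}.

Put $\lambda=(3+\sqrt5)/2$ and $\mu=i\log\lambda/2\pi$, so that $e^{2\pi i\mu}=\lambda^{-1}$. Let $s\mapsto s'$ be the conjugation of $\ZZ[\lambda]$. The lattice
$$\Sigma=\{(s+it,\,s'+it') : s,t\in\ZZ[\lambda]\}\subset\CC^2$$
is preserved by $\operatorname{diag}(\lambda,\lambda^{-1})$. On $\CC^5$, with coordinates $(u,w,v,x,y)$, consider the flat metric
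$$g_0=2\,du\,dv+dw^2+2\,dx\,dy .$$
Let $\Gamma_0$ be the group of translations of $(v,x,y)$ by $(\frac12\ZZ+\mu\ZZ)\times\Sigma$. Let $\Gamma$ be generated by $\Gamma_0$ and the following isometries, where unlisted coordinates are fixed:
\begin{align*}
A&: u\mapsto u+1, & B&:(u,w,v)\mapsto(u+i,\ w+u+\tfrac i2,\ v-w-\tfrac u2),\\
C&: w\mapsto w+1, & D&:(w,x,y)\mapsto(w+\mu,\ \lambda x,\ \lambda^{-1}y).
\end{align*}
All four normalize $\Gamma_0$, and $A,C,D$ commute. If $T_s$ is the translation $v\mapsto v+s$, then
$$BA=C\,T_{-1/2}\,AB,\qquad BC=T_{-1}\,CB,\qquad BD=T_{-\mu}\,DB .$$
Thus $\Gamma_1=\langle\Gamma_0,C,D\rangle$ is normal in $\Gamma$. The group $\Gamma/\Gamma_1$ acts faithfully on $u$ as the lattice $\ZZ+i\ZZ$, and $\Gamma_1/\Gamma_0$ acts faithfully on $w$ as the lattice $\ZZ+\mu\ZZ$. Looking successively at $u$, $w$ and $(v,x,y)$, we see that $\Gamma$ acts freely, properly and cocompactly. So $M_5=\Gamma\backslash\CC^5$ is a compact manifold, and $g_0$ descends to it.

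The function $\theta(u)=\sum_{m\in\ZZ}e^{-\pi m^2+2\pi imu}$ satisfies $\theta(u+1)=\theta(u)$ and $\theta(u+i)=e^{\pi-2\pi iu}\theta(u)$, and it vanishes at $(1+i)/2$. Hence $\theta(u)e^{2\pi iw}$ is invariant under $\Gamma_0,A,B,C$ and is multiplied by $\lambda^{-1}$ under $D$. The form
$$\alpha=\theta(u)\,e^{2\pi iw}\,dx$$
therefore descends to $M_5$. It is not identically zero, and it vanishes along a divisor.

\begin{proof}[Proof of Theorems \ref{main}(ii) and \ref{conn}(ii)]
Put $g_t=g_0+t\alpha^2$. This is $g_0+\phi\,dx^2$ with $\phi=t\,\theta(u)^2e^{4\pi iw}$. It has the same determinant as $g_0$, so it is a holomorphic Riemannian metric on $M_5$. Since $\phi$ does not depend on $y$, the usual formula for a pp-wave gives
$$\operatorname{Ric}(g_t)=-\tfrac12\,(2\partial_u\partial_v\phi+\partial_w^2\phi)\,dx^2=8\pi^2t\,\alpha^2 .$$
For $t\neq0$ the Ricci tensor vanishes at some points and not at others, so $g_t$ is not locally homogeneous.

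Forgetting the coordinate $v$ gives a compact quotient $M_4$ of $\CC^4$ by affine maps of determinant $1$. The form $\alpha$ descends to $M_4$ and is not locally homogeneous. Products with flat tori give all higher dimensions in both statements.
\end{proof}

\section{Rigid geometric structures}

From now on $M$ is compact and connected of dimension $n$, with a holomorphic affine connection $\nabla$ and a volume form $\Omega$. Let $\rho:P\to M$ be the frame bundle and $G=GL(n,\CC)$. A \emph{tensor} is an equivariant holomorphic map from $P$ to a finite-dimensional rational representation of $G$.

\begin{definition}
Let $R^m(M)$ be the bundle of $m$-jets of charts, with structure group $D^m$. A \emph{holomorphic geometric structure of affine type} is an equivariant holomorphic map $\psi$ from $R^m(M)$ to an affine variety with an algebraic action of $D^m$.
\end{definition}

Exponential charts give a $G$-equivariant map $P\to R^m(M)$. Composing it with $\psi$ and with an equivariant linear embedding of the target gives a tensor. A local automorphism of $\nabla$ preserves $\psi$ if and only if it preserves this tensor. It is therefore enough to study tensors.

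Fix a family $\mathcal T$ of tensors containing $\Omega$. The \emph{Killing algebra} $\kk$ is the sheaf of holomorphic vector fields preserving $\nabla$ and all members of $\mathcal T$. The words \emph{invariant} and \emph{orbit} refer to the local flows of $\kk$; orbits are connected.

The connection parallelizes $P$ by vector fields $e_i$, the standard horizontal and vertical fields. Let $\mathcal A$ be the algebra generated by the components of the members of $\mathcal T$, of the torsion and the curvature, and of all their covariant derivatives. It is stable under $G$ and under the $e_i$, and it contains the functions $c_{ij}^l$ defined by $[e_i,e_j]=\sum c_{ij}^le_l$. Lifted to $P$, the Killing fields are the fields that commute with the $e_i$ and annihilate $\mathcal A$. Put $\mathcal D=\bigcap_{f\in\mathcal A}\ker df\subset TP$. We recall the proof of the following classical fact \cite{No,Gr}.

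\begin{lemma}
The sheaf $\kk$ is locally constant, and for each $p\in P$ evaluation is an isomorphism from its stalk onto $\mathcal D_p$.
\end{lemma}

\begin{proof}
Let $\phi_t$ be the flow of a constant combination $e$ of the $e_i$. The expansion $f\circ\phi_t=\sum t^je^jf/j!$ shows that $\phi_t$ preserves $\mathcal D$. So $\mathcal D$ has constant rank, and $D_{e_i}\xi=[e_i,\xi]$ defines a connection on it. Its curvature sends $\xi$ to $-\sum\xi(c_{ij}^l)e_l=0$. Its flat sections are the Killing fields.
\end{proof}

We write $\kk$ also for a stalk, $\underline\kk$ for the associated flat bundle, and $\ii_x$ for the isotropy algebra at $x$. By compactness of $M$, there is a tensor $\Phi:P\to W$ with components in $\mathcal A$ such that $\ker d\Phi=\mathcal D$. The leaves of $\mathcal D$ are the components of the fibres of $\Phi$, and they project onto the orbits. For $p$ above $x$, the algebra $\ii_x$ is the Lie algebra of the stabilizer of $\Phi(p)$ in $G$.

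Let $k$ be the largest dimension of an orbit, and let $r=n-k$.

\begin{lemma}\label{alg}
(i) The closure $\bar F$ of an orbit $F$ is an irreducible analytic set, and $F$ is Zariski open in its smooth part.

(ii) There are invariant meromorphic functions $f_1,\dots,f_r$ on $M$ with $df_1\wedge\dots\wedge df_r\neq0$, and a nonzero tensor $\sigma$ such that every $f_i\sigma$ is holomorphic.
\end{lemma}

\begin{proof}
Compactify $P$ by the projective bundle $\bar P=\mathbf P(\operatorname{Hom}(\CC^n,TM)\oplus\OO)$. The map $\Phi$ is meromorphic on $\bar P$. So the closure $\bar L$ of a leaf $L$ above $F$ is irreducible analytic, and so is $\bar F=\rho(\bar L)$, which has the dimension of $F$. The singular locus of $\bar F$ is invariant. Hence the points of $\bar F$ whose orbit has dimension $\dim F$ form a Zariski open subset of the smooth part. This subset is connected, so it equals $F$.

By the theorems of Remmert and Chow, the Zariski closure $X$ of $\Phi(P)$ is irreducible of dimension $\operatorname{rank}\Phi=n+n^2-\dim\kk$. A general $G$-orbit in $X$ has dimension $n^2-(\dim\kk-k)$, so its codimension is $r$. By Rosenlicht's theorem \cite{Ro}, there are $r$ algebraically independent $G$-invariant rational functions $f_i$ on $X$. The ideal of those $h\in\CC[X]$ for which all $hf_i$ are regular is nonzero and $G$-stable. Any nonzero finite-dimensional submodule of it defines a suitable $\sigma$.
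\end{proof}

We denote by $\hat F\to\bar F$ a canonical resolution of singularities \cite{BM}. It is an isomorphism over $F$. Local flows lift to it, and hence so do Killing fields.

Along a leaf $L$, the subspace $\mathcal D$ is constant in the frame $(e_i)$. Thus, once a base point $p\in L$ is chosen, each $\beta\in\Lambda^j\kk^*$ extends to a unique invariant form $\beta^L$ on all of $L$. Up to sign, $\beta\mapsto\beta^L$ carries the Chevalley--Eilenberg differential to $d$. We obtain a linear map
$$\kappa_L:H^*(\kk)\longrightarrow H^*(L,\CC).$$

\begin{proof}[Proof of Corollary \ref{cor}]
Take for $\mathcal T$ the family of all tensors. We shall prove in Sections 5 and 6 that $\kk$ is transitive. By hypothesis its isotropy is trivial. So $\Phi(P)$ is a single $G$-orbit with finite stabilizer, and a leaf $L$ is a finite cover of $M$. Since $L$ is parallelizable, Wang's theorem \cite{Wa} applies.
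\end{proof}

\section{The fibration by orbits}

We prove Theorem \ref{fib} for an arbitrary family $\mathcal T$. We may assume $k\geq1$.

Let $F$ be an orbit of dimension $k$, and let $\eta$ be a local invariant holomorphic $k$-form on $F$. For $x\in F$ put
$$c_x(\eta)(\xi_1,\dots,\xi_k)=\eta(\xi_1(x),\dots,\xi_k(x)),\qquad \xi_i\in\kk .$$
Since $\eta$ is closed and invariant, $c_x(\eta)$ is a cocycle of $\kk$. Its derivative in $x$ along a Killing field is a coboundary, by Cartan's formula. So the class $[c(\eta)]\in H^k(\kk)$ is locally constant on $F$.

Let $\HH$ be the flat bundle on $M$ with fibre $H^k(\kk)$. Contracting $\Omega$ with $k$ Killing fields gives a holomorphic section of $\Lambda^k\underline\kk^*\otimes\Lambda^rT^*M$, which vanishes exactly on the orbits of dimension less than $k$. Along an orbit $F$ of dimension $k$ it equals $c(\Omega/\nu)\otimes\nu$, where $\nu$ is any local invariant generator of the determinant of the conormal bundle of $F$. By continuity it takes values in cocycles everywhere. Passing to cohomology, we get
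$$\gamma\in H^0(M,\HH\otimes\Lambda^rT^*M),\qquad \gamma|_F=[c(\Omega/\nu)]\otimes\nu .$$
We will show that $\gamma$ has no zeros.

\subsection{Compact orbits on a dense open set}

\begin{lemma}\label{key}
Let $L$ be a leaf above an orbit $F$ of dimension $k$, and let $\eta$ be a holomorphic $k$-form on $\hat F$. If $a\in H^k(\hat F,\CC)$ pulls back to zero on $L$, then $\int_{\hat F}a\cup\bar\eta=0$.
\end{lemma}

\begin{proof}
Choose a resolution $Z$ of $\bar L$ with a holomorphic map $\hat\rho:Z\to\hat F$ lifting $\rho$, and with a simple normal crossing divisor $D$ such that $Z\setminus D$ is an open subset of $L$. Write $\dim Z=k+j$. Let $\omega$ be the pull-back to $Z$ of a curvature form of $\OO_{\bar P}(1)$ that is positive on the fibres of $\bar P\to M$.

The form $\zeta=\hat\rho^*\bar\eta\wedge\omega^j$ is closed of type $(j,k+j)$. It restricts to zero on every component of $D$, for reasons of type. The cohomology of $D$ is computed by the \v Cech--de Rham complex of its components and their intersections, so $[\zeta]$ vanishes in $H^*(D)$. Therefore $[\zeta]$ comes from $H^*_c(Z\setminus D)$. Since $\hat\rho^*a$ vanishes on $Z\setminus D$, we get
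$$0=\int_Z\hat\rho^*a\cup[\zeta]=\delta\int_{\hat F}a\cup\bar\eta ,$$
where $\delta>0$ is the integral of $\omega^j$ over a general fibre of $\hat\rho$.
\end{proof}

\begin{lemma}\label{closed}
Let $F$ be an orbit of dimension $k$. Suppose that each point of $\hat F$ lies in a coordinate ball $U$ such that $U\cap F$ carries a square integrable invariant holomorphic $k$-form $\eta$ with $[c(\eta)]\neq0$. Then $F$ is compact.
\end{lemma}

\begin{proof}
Being square integrable, $\eta$ extends holomorphically to $U$. The cocycle $c_x(\eta)$ is then defined and continuous for $x\in U$. Its class is constant and nonzero on the connected dense set $U\cap F$, hence on $U$. So $c_x(\eta)\neq0$, and the lifted Killing fields span $T_x\hat F$ for all $x\in U$. The proper invariant analytic set $\hat F\setminus F$ must be empty.
\end{proof}

\begin{proposition}\label{generic}
There is a nonempty invariant Zariski open set $M_0\subset M$ on which the orbits are the fibres of a proper holomorphic submersion.
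\end{proposition}

\begin{proof}
Let $M_1$ be the invariant Zariski open set where the orbits have dimension $k$ and $f=(f_1,\dots,f_r)$ is a holomorphic submersion to $\CC^r$. The orbits in $M_1$ are the components of the fibres of $f|_{M_1}$. By Fubini's theorem, the form $\eta=\Omega/(df_1\wedge\dots\wedge df_r)$ is square integrable on some orbit $F\subset M_1$. It extends holomorphically to $\hat F$.

If $[c(\eta)]$ were zero, then $\rho^*\eta=c(\eta)^L$ would be exact on a leaf $L$ above $F$. Lemma \ref{key} would give $\int\eta\wedge\bar\eta=0$, which is false. Hence $F$ is compact, by Lemma \ref{closed}.

Resolve the indeterminacy of $f$ by a modification $M'\to M$ that is an isomorphism over $M_1$. Let $M'\to B'$ be the Stein factorization of $M'\to(\mathbf P^1)^r$. The orbit $F$ is a whole fibre of $M'\to B'$. So the image of $M'\setminus M_1$ is a proper analytic subset of $B'$. Take for $M_0$ the preimage of its complement.
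\end{proof}

\subsection{Extending the dense open set to $M$}

Write $F_b$ for the fibres in $M_0$. Given a local volume form $\nu$ on the base, let $\Omega_b$ be the form $\Omega/\nu$ on $F_b$. Over a ball in the base we identify the spaces $H^k(F_b,\CC)$ with each other. Then $b\mapsto[\Omega_b]$ is holomorphic, and $\langle a,a'\rangle=i^{k^2}\int a\cup\bar a'$ is a fixed Hermitian form. The tensor
$$\Theta=\langle\Omega_b,\Omega_b\rangle\ \nu\otimes\bar\nu$$
is independent of $\nu$ and real analytic on $M_0$. Fix Hermitian metrics on $TM$ and $\HH$.

\begin{proposition}\label{bound}
There is a constant $C$ such that $\|\Theta\|\leq C\|\gamma\|^2$ on $M_0$.
\end{proposition}

\begin{proof}
Over a ball $U$ in the base, choose a holomorphic family of frames $p_b$ at points $x_b\in F_b$. Trivialize $\kk$ along this family and put $c_b=c_{x_b}(\Omega_b)$. Fix $b'\in U$, and let $L$ be the leaf through $p_{b'}$. We claim that
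\begin{equation}\label{period}
\rho^*[\Omega_b]=\kappa_L([c_b])\quad\text{in }H^k(L,\CC),\text{ for all }b\in U .
\end{equation}
Let $z$ be a $k$-cycle in $L$. For $b$ near $b'$, let $j_b$ be the time-one flow of the small constant combination of the $e_i$ that sends $p_{b'}$ to $p_b$. It is defined on a connected relatively compact open subset of $L$ containing $z$ and $p_{b'}$. It preserves every local Killing field, so it maps this subset into the leaf through $p_b$. The form $j_b^*\rho^*\Omega_b$ is invariant and has the value $c_b$ at $p_{b'}$, so it equals $c_b^L$. Hence the two sides of (\ref{period}) have the same period on $z$ when $b$ is near $b'$. Both periods are holomorphic in $b$, and the claim follows.

Suppose that $\sum a_i[c_{b_i}]=0$. By (\ref{period}) and Lemma \ref{key}, $\sum a_i\langle\Omega_{b_i},\Omega_{b'}\rangle=0$ for every $b'\in U$. There is thus a Hermitian form $Q$ on $H^k(\kk)$ with
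$$Q([c_b],[c_{b'}])=\langle\Omega_b,\Omega_{b'}\rangle\qquad(b,b'\in U).$$
On the universal cover $\tilde M$ the bundle $\HH$ is trivial, and $\Theta=Q(\gamma,\gamma)$ on a nonempty open set. By analyticity this holds on the whole preimage of $M_0$, which is connected. The right side is defined on all of $\tilde M$. Restricting it to a compact set that covers $M$ gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fib}]
On $F_b$, the measure $i^{k^2}\Omega_b\wedge\bar\Omega_b$ is comparable to $\|\nu\|^{-2}d\mathrm{vol}$, with uniform constants. So the integrals $\int_{F_b}\|\Theta\|^{-1}d\mathrm{vol}$ are bounded. By Proposition \ref{bound},
\begin{equation}\label{int}
\int_{F_b}\|\gamma\|^{-2}\,d\mathrm{vol}\leq C'
\end{equation}
with $C'$ independent of $b$. In particular the volumes of the $F_b$ are bounded.

Let $x\in M$, and choose fibres $F_{b_j}$ through points tending to $x$. By Bishop's compactness theorem \cite{Bi}, a subsequence converges, as currents and as sets, to an effective analytic $k$-cycle. Let $F'$ be an irreducible component of the limit that contains $x$. It is invariant. Passing to the limit with the continuous functions $(\|\gamma\|^2+\epsilon)^{-1}$, and then letting $\epsilon\to0$, we see that (\ref{int}) holds for $F'$. So $\gamma$ is not identically zero on $F'$. It follows that $F'=\bar F$ for an orbit $F$ of dimension $k$, and $\gamma$ has no zeros on $F$.

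Let $U$ be a small ball in $\hat F$, and trivialize $\HH$ on it. On the connected set $U\cap F$ we can write $\gamma=\gamma_0\otimes\nu$, with $\gamma_0\in H^k(\kk)$ constant and nonzero and with $\nu$ invariant. The form $\eta=\Omega/\nu$ has class $\gamma_0$, and it is square integrable by (\ref{int}). Lemma \ref{closed} gives $F=F'$.

Thus every point lies on a compact orbit of dimension $k$, the volumes of these orbits are bounded, and $\gamma$ has no zeros. A foliation by compact leaves of bounded volume has finite holonomy, and its leaf space is an orbifold \cite{Ep}. The functions $f_1,\dots,f_r$ show that this orbifold, of dimension $r$, is Moishezon. If there is an open orbit, or if $M$ has algebraic dimension zero, then $r=0$.
\end{proof}

\section{Local homogeneity in dimension $4$}

In Sections 5 and 6, $\mathcal T$ is the family of \emph{all} holomorphic tensors on $M$. We assume $r\geq1$ and look for a contradiction.

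We may pass freely to finite unramified covers. Indeed, a component of a tensor on a finite cover is a root of a monic polynomial with coefficients in $\mathcal A$, so $\kk$ does not change. We need only treat the largest dimension in each theorem. The tensor $\sigma$ of Lemma \ref{alg} is nonzero and vanishes along the poles of $f_1$, and such a tensor persists on the product of $M$ with a torus.

\subsection{The base of the fibration}

This subsection does not use a metric. Let $\pi:M\to B$ be the fibration by orbits, $\V$ its vertical bundle and $\V^\circ$ its conormal bundle. Put $K=\pi^*K_B=\det\V^\circ$. The volume form identifies $K$ with $\det\V$. Invariant sections of tensor powers of $\V^\circ$ and its dual are orbifold tensors on $B$.

We may assume that $\sigma$ is a section of some $TM^{\otimes a}\otimes T^*M^{\otimes b}$. Given a filtration of this bundle by invariant subbundles, the \emph{leading term} of $\sigma$ is its image in the graded piece of the smallest step containing it. The leading term $s$ is nonzero and invariant, and all the $f_is$ are holomorphic. In particular, \emph{$s$ has zeros}.

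Call a line bundle with an action of $\kk$ \emph{invariantly flat} if it has a flat connection whose local flat sections are invariant. If a power of $K$ is invariantly flat, the same power of $K_B$ is flat. We will use two sources of such bundles:
\begin{itemize}
\item if $\dim H^k(\kk)=1$, then $\gamma$ identifies $K$ with $\HH^*$, so $K$ is invariantly flat;
\item if $\kk$ is unimodular, then $\det\underline\kk$ is invariantly flat.
\end{itemize}

\begin{lemma}\label{base}
(i) We have $r<n$.

(ii) If $k=1$, then $\V^{12}$ is trivial.

(iii) If $r=2$, the surface underlying $B$ is projective. If moreover a positive power of $K_B$ is flat, all holomorphic tensors on $B$ are parallel for some K\"ahler metric.

(iv) If $r=1$, then after a finite cover $\pi$ is a submersion onto a smooth curve of genus at least $1$.

(v) A nonzero holomorphic section of a flat bundle on an elliptic curve has no zeros.
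\end{lemma}

\begin{proof}
(i) If $r=n$, then $M$ is Moishezon. A Moishezon manifold with a holomorphic affine connection is finitely covered by a torus \cite[\S3]{BD1}. Then $\sigma$ has no zeros, a contradiction.

(ii) The holonomy covers of the orbits have trivial canonical bundle. They form, locally, smooth families of curves of genus one. The modular discriminant is a nowhere vanishing section of $\V^{-12}$.

(iii) A normal Moishezon surface with rational singularities is projective \cite{Ar}, so $B$ is a K\"ahler orbifold. If $c_1(B)=0$, the orbifold Calabi--Yau theorem \cite{Ca,Fa} gives a Ricci-flat K\"ahler metric. Holomorphic tensors are then parallel, by Bochner's formula.

(iv) Let $\HH_0\subset\HH$ be the smallest flat subbundle in which $\gamma$ takes its values. It is spanned by the classes $[c_b]$, each of which is a single-valued flat section along $F_b$. So the monodromy of $\HH_0$ factors through $\pi_1^{\rm orb}(B)$. If this group were finite, the components of $\gamma$ would give a nonzero holomorphic $1$-form on a compact simply connected orbifold curve, which is impossible. Hence it is infinite, and $B$ has a finite orbifold cover which is a smooth curve of positive genus. Pull $M$ back to this cover.

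(v) The monodromy is abelian, so the bundle is filtered by line bundles of degree zero.
\end{proof}

The next lemma is Bogomolov's classical argument \cite{Bo}.

\begin{lemma}\label{bog}
Let $s$ be a nonzero holomorphic section of $S^b(\Lambda^p\V^\circ)$, with $b\geq1$, which is a $b$-th power at every point. If all the $f_is$ are holomorphic, then $p=r$.
\end{lemma}

\begin{proof}
Being a tensor, $s$ is invariant and descends to $B$. Choose a smooth projective variety $\hat B$, generically finite over $B$, on which $s=\beta^b$ and $f_i=h_i^b$ for a meromorphic $p$-form $\beta$ and meromorphic functions $h_i$. The forms $\beta$ and $h_i\beta$ are holomorphic. Indeed, near a general point of any divisor of $\hat B$, the map to $B$ lifts to an orbifold chart after a ramified cover, and a pole would survive such a cover. So these forms are closed, and $dh_i\wedge\beta=0$ for all $i$. Since the $dh_i$ are generically a basis of $T^*\hat B$, we get $p=r$.
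\end{proof}

For the rest of this section, $n=4$ and $\nabla$ is the Levi-Civita connection of $g$. We identify $TM$ with $T^*M$ and $\V^\circ$ with $\V^\perp$. The restriction of $g$ to $\V^\perp$ is a section $q$ of $S^2TB$.

If $\xi\in\ii_x$, then $\nabla\xi(x)$ is skew-symmetric. Its image lies in $\V_x$, because $\xi$ is tangent to the foliation. As $\nabla\xi(x)$ determines $\xi$, we obtain bundle inclusions and an exact sequence
\begin{equation}\label{iso}
\ii\subset\Lambda^2\V,\qquad 0\to\ii\to\underline\kk\to\V\to0 .
\end{equation}

If $\ell\subset TM$ is an isotropic line subbundle, the orientation splits $\ell^\perp/\ell$ into two isotropic line bundles $N$ and $N^{-1}$. The preimage $\F\subset\ell^\perp$ of $N$ is an isotropic plane field, with $\F^\perp=\F$ and $\Lambda^2\F=\ell\otimes N$. The bundle $TM$ is filtered with graded pieces $\ell,N,N^{-1},\ell^{-1}$.

\subsection{Orbits of dimension at most $2$}

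The case $k=0$ is excluded by Lemma \ref{base}(i).

\begin{proposition}
The orbits are not curves.
\end{proposition}

\begin{proof}
Suppose $k=1$, so $r=3$. After a finite cover, $\V$ is spanned by a nowhere vanishing vector field $\xi$, and $g(\xi,\xi)$ is constant.

If $g(\xi,\xi)=0$, take $\ell=\V$. The leading term of $\sigma$ is a section of some $N^b$. It has zeros, so $b\neq0$. Exchanging $N$ and $N^{-1}$ if necessary, we may assume $b>0$. Since $N\cong\Lambda^2\F\subset\Lambda^2\V^\perp$, this contradicts Lemma \ref{bog} with $p=2$.

If $g(\xi,\xi)\neq0$, then $TM=\OO\oplus\V^\perp$ has structure group $SO(3,\CC)=PSL(2,\CC)$. We may replace $\sigma$ by a nonzero component, which is a field of binary forms of some degree $2j$. Its homogeneous invariants of positive degree are holomorphic functions with zeros, so they vanish identically. By Hilbert's criterion, $\sigma$ has at a general point a root of multiplicity $j+b$ with $b>0$. This root is unique. Outside codimension two it defines an isotropic line subbundle $\ell\subset\V^\perp$. For the corresponding filtration, the leading term $s$ of $\sigma$ is a section of $\ell^b\subset S^b\V^\perp$. By Hartogs' theorem $s$ and the $f_is$ extend to $M$. This contradicts Lemma \ref{bog} with $p=1$.
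\end{proof}

\begin{proposition}
The orbits are not surfaces.
\end{proposition}

\begin{proof}
Suppose $k=r=2$. By (\ref{iso}), $\kk$ has dimension $2$ or $3$. If $\dim H^2(\kk)=1$, then $K$ is invariantly flat. Otherwise $\dim H^2(\kk)\geq2$, because $\gamma\neq0$, and so $\dim\kk=3$. A non-unimodular Lie algebra of dimension $3$ has Betti numbers $b_3=0$ and $b_2=b_1-1\leq1$. Hence $\kk$ is unimodular. As $\ii=\Lambda^2\V=K$, the bundle $K^2=\det\underline\kk$ is invariantly flat.

In both cases Lemma \ref{base}(iii) applies. Nonzero tensors on $B$ have no zeros, and $q$ has constant rank.

If $q=0$, then $\V=\V^\perp$, and $TM$ is an extension of $\pi^*TB$ by $\pi^*T^*B$. The leading term of $\sigma$ is a nonzero tensor on $B$ with zeros, which is impossible.

If $q$ has rank $1$, put $\ell=\V\cap\V^\perp$. The bundle $TM$ has graded pieces $\ell$, $\V/\ell$, $\V^\perp/\ell$ and $\ell^{-1}$. The metric trivializes the squares of the two middle pieces, and so $\ell^2\cong K^2$. The square of the leading term of $\sigma$ is a section of a power of $K_B$ with zeros, which is again impossible.

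If $q$ has rank $2$, then $TM=\V\oplus\V^\perp$. After a finite cover, both summands split into isotropic line bundles. These inherit invariant holomorphic connections from $\nabla$, by projection. So a nonzero component $s$ of $\sigma$ is an invariant section, with zeros, of a line bundle with an invariant connection. The restriction of $\nabla s/s$ to $\V^\perp\cong\pi^*TB$ is invariant and descends to a meromorphic $1$-form on $B$. Locally this form is $dh/h$ plus a holomorphic form, where $h$ is an equation for the divisor of $s$. On a general hyperplane section of $B$ it has at least one pole, and all its residues are positive. This contradicts the residue theorem.
\end{proof}

\subsection{Orbits of dimension $3$}

Now $r=1$, and $\pi$ is a submersion onto a curve of genus at least $1$. We denote by $u$ a local coordinate on $B$ and by $Y$ its gradient on $M$.

Suppose first that $q\neq0$. As $q$ is a section of $TB^{\otimes2}$, the curve $B$ is elliptic and $q$ has no zeros. For a flat coordinate $u$, the field $Y$ is global and lifts a nonzero translation field. Then $\nabla_Y$ defines a holomorphic connection on the direct image of any tensor bundle. But $\sigma$ is a nonzero section of such a direct image, and it vanishes at the poles of $f_1$. This contradicts Lemma \ref{base}(v).

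So $q=0$. The line bundle $K=\V^\perp\subset\V$ is isotropic and is spanned by $Y$. Put $S=\V/K=N\oplus N^{-1}$. The Hessian $h_u=\nabla du$ is symmetric and invariant, and it has three further properties.
\begin{itemize}
\item We have $h_u(Y,\cdot)=\frac12d\,g(Y,Y)=0$.
\item The form induced by $h_u$ on $S$ is trace free. Its trace is $\operatorname{div}Y$, which is constant on each fibre $F_b$. Since $(\operatorname{div}Y)\,\Omega_b=d\,\iota_Y\Omega_b$ is exact, this constant is zero.
\item The class of $h_u$ modulo $du^2$ is multiplied by $du'/du$ under a change of coordinate. It thus defines a global section $h$ of $K^{-1}\otimes(S^2T^*M/K^2)$.
\end{itemize}

\begin{proposition}
The curve $B$ is elliptic.
\end{proposition}

\begin{proof}
Suppose that the genus is at least $2$. Then $K_B$ has no holomorphic connection. Hence $h\neq0$, since otherwise $\nabla$ would induce one. For the same reason $\dim H^3(\kk)\geq2$, and in particular $\ii\neq0$.

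\emph{The isotropy.} An element of $\ii_x\subset\Lambda^2\V_x$ acts on $S_x$ with eigenvalues $\pm t$, and it annihilates $du$ and $h_u$ at $x$. Suppose $t\neq0$. The trace-free form induced by $h_u$ on $S_x$ is then zero, so $h_u=du\cdot\tau$ at $x$ for a covector $\tau$ with $\tau(Y)=0$. This covector is annihilated too, so it vanishes on $S_x$. Therefore $h(x)=0$.

It follows that $t=0$ at a general point, hence everywhere. In other words, $\ii=K\otimes E\subset K\wedge\V$ for an invariant subbundle $E\subset S$. The element $Y\wedge e$ acts by
\begin{equation}\label{null}
v\longmapsto g(e,v)\,Y-du(v)\,e .
\end{equation}
It annihilates $h_u$ only if $h_u(e,\cdot)=0$. As $h\neq0$, we have $E\neq S$. So $E$ is a line bundle, $\dim\kk=4$, and (\ref{iso}) gives $\det\underline\kk=K^2\otimes E$.

The form $h_u$ descends to the quotient of $TM$ by the preimage of $E$. The dual of this quotient is an extension of $(S/E)^*\cong E$ by $K$. So the leading term of $h$ is a nonzero invariant section of $K^{-1}\otimes E^2$ or of $E$. Using a nonzero holomorphic $1$-form on $B$, we obtain for every $j\geq1$ a nonzero invariant section $s$ of $(K^j\otimes E)^2$ that has zeros. Consequently,
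\begin{equation}\label{notflat}
K^j\otimes E\ \text{ is not invariantly flat for any }j\geq1 .
\end{equation}
For otherwise the logarithmic derivative of $s$ would be a meromorphic form on $B$ with a positive sum of residues. Taking $j=2$, we find that $\kk$ is not unimodular.

\emph{The Killing algebra.} Let $\chi=\operatorname{tr}\operatorname{ad}$ and $\kk_0=\ker\chi$, and choose $a\in\kk$ with $\chi(a)=1$. Let $\lambda_1,\lambda_2,\lambda_3$ be the eigenvalues of $\operatorname{ad}a$ on $\kk_0$; their sum is $1$. The element $a$ acts by $-1$ on $H^3(\kk_0)$. By the Hochschild--Serre sequence, $H^3(\kk)$ is therefore the cokernel of $a$ on $H^2(\kk_0)$.

The eigenvalues of $a$ on $\Lambda^2\kk_0^*$ are the $\lambda_i-1$. Since $\dim H^3(\kk)\geq2$, the $\lambda_i$ must be $1,1,-1$. No sum of two of them is an eigenvalue, so $\kk_0$ is abelian and $H^2(\kk_0)=\Lambda^2\kk_0^*$. The same inequality now shows that $\operatorname{ad}a$ is diagonalizable on $\kk_0$. Hence $\zz=(\operatorname{ad}a-1)\kk_0$ is a one-dimensional ideal, on which $\kk$ acts by $-\chi$. It is preserved by all automorphisms of $\kk$, so it defines a flat subbundle $\underline\zz\subset\underline\kk$.

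Let $\xi$ span $\ii_x$. By (\ref{null}), $\xi$ acts nilpotently on $\kk/\ii_x=\V_x$, with image $K_x$. In particular $\xi\in\kk_0$. As $\kk_0$ is abelian, this image is spanned by the class of $[a,\xi]$, which is also the class of $[a,\xi]-\xi\in\zz$. So evaluation is an isomorphism $\underline\zz\to K$, and
$$K^3\otimes E\cong\det\underline\kk\otimes\underline\zz .$$
On flat sections of the right side, $\kk$ acts by $\chi-\chi=0$. This contradicts (\ref{notflat}).
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}(i)]
Take a flat coordinate $u$ on $B$. Then $du$, $Y$ and $h_u$ are global, and $K$ is trivial. The leading term of $\sigma$ is a section of some $N^b$ whose divisor is the pull-back of a nonzero effective divisor on $B$. We may assume $b>0$.

After pulling back by an isogeny of degree $b$, we have $N^b=\pi^*\mathcal L^b$ for a line bundle $\mathcal L$ of positive degree. After a further finite cover, which trivializes $N\otimes\pi^*\mathcal L^{-1}$, and a Stein factorization, we may assume that $N=\pi^*\mathcal L$. Thus $N^{-1}$ and $N^{-2}$ have no nonzero sections. Choose a nonzero section $s$ of $\mathcal L$, with divisor $\sum m_pp\neq0$.

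\emph{The plane field $\F$ is parallel.} The pairing $h_u(\F,\cdot)$ is a section of $N^{-1}\otimes(TM/K)^*$. The graded pieces of this bundle are $N^{-2}$, $\OO$ and $N^{-1}$. The components in $N^{-2}$ and $N^{-1}$ vanish for lack of sections. The component in $\OO$ is half the trace of $h_u$, which is zero. So $h_u(\F,\cdot)=0$. If $(Y,m)$ is a local frame of $\F$, then $g(\nabla Y,m)=0$ and $g(\nabla m,Y)=0$. Also $g(\nabla Y,Y)=g(\nabla m,m)=0$. Hence $\nabla$ preserves $\F=\F^\perp$.

View $\pi^*s$ as a section $\beta$ of $\Lambda^2\F\cong N$, that is, as a holomorphic $2$-form on $M$. Then $\nabla\beta=\omega\otimes\beta$ for a meromorphic $1$-form $\omega$. Near $\pi^{-1}(p)$ we have
$$\omega=m_p\,\frac{du}{u-p}+\text{a holomorphic form}.$$
So $\omega|_\V$ is holomorphic, and $\omega(Y)$ is a constant $c$. The function $g(\omega,\omega)$ is holomorphic on the general fibre, so it is an elliptic function of $u$. Since $g(du,du)=0$, its poles are at most simple, with residues $2cm_p$. The sum of these residues is zero, so $c=0$.

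Now $\omega|_\F$ is a holomorphic section of $(\F/K)^*=N^{-1}$, so it vanishes. Since $\beta$ is a generator of the second exterior power of the annihilator of $\F$ at a general point, we get $d\beta=\omega\wedge\beta=0$. Write $\beta=du\wedge\vartheta$, where $\vartheta$ is a holomorphic section of $\V^*$. Then $\vartheta$ is closed on every fibre. Its cohomology class is a holomorphic section of the flat bundle $R^1\pi_*\CC\otimes\OO_B$. A nonzero closed holomorphic $1$-form on a compact manifold is not exact, so this section vanishes exactly at the zeros of $s$. This contradicts Lemma \ref{base}(v).

All cases with $r\geq1$ are now excluded. So $\kk$ is transitive, and every structure of affine type is locally homogeneous.
\end{proof}

\section{Connections in dimension $3$}

We prove Theorem \ref{conn}(i). Let $n=3$, and keep the notation of \S5.1. By Lemma \ref{base}(i), $r$ is $1$ or $2$.

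If $r=2$, then $K\cong\V$ is torsion by Lemma \ref{base}(ii). A trivializing section of $K^{12}$ is a tensor, hence invariant, so $K_B$ is torsion. The bundle $TM$ is an extension of $\pi^*TB$ by $\pi^*K_B$. The leading term of $\sigma$ is then a nonzero tensor on $B$ with zeros, contrary to Lemma \ref{base}(iii).

So $r=1$, and $\pi$ is a submersion onto a curve of genus at least $1$. The fibres have trivial canonical bundle. They are K3 surfaces, primary Kodaira surfaces or tori \cite{BHPV}, and all are of the same type. They are not K3 surfaces, since on a simply connected fibre $\kk$ would give nonzero global vector fields.

\subsection{Kodaira fibres}

A primary Kodaira surface is a smooth elliptic fibration over its Albanese torus, which is an elliptic curve. Its holomorphic $1$-forms come from that curve. The relative Albanese map therefore writes $\V$ as an extension of two line bundles, each coming from the vertical bundle of a smooth family of curves of genus one. The discriminant shows that both are torsion. Hence so is $K=\det\V$, and $TM$ is filtered by torsion line bundles. The leading term of $\sigma$ then has no zeros, a contradiction.

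\subsection{Torus fibres}

Here $\V=\pi^*U$ for a rank two bundle $U$ on $B$, with $\deg U=\deg K_B$. The periods of the fibres form a local system $\Lambda$ of sections of $U$, and $U$ is a quotient of the flat bundle $\Lambda\otimes\OO_B$. If $B$ is elliptic, $U$ is thus semistable of degree zero, so it is filtered by line bundles of degree zero. Again the leading term of $\sigma$ has no zeros.

Suppose finally that $\deg K_B>0$. For large $m$ the bundle $U\otimes K_B^m$ is globally generated, and its sections are tensors on $M$. So Killing fields commute with the translations of the fibres. They are therefore local sections of $U$, and $\kk$ is a local system on $B$. Taking first jets, we get
$$0\to\ii\to\underline\kk\to U\to0,\qquad \ii\subset U\otimes K_B .$$
Since $\deg\ii=-\deg K_B<0$, the rank of $\ii$ is neither $0$ nor $2$. Hence $\dim\kk=3$.

We claim that $\Lambda\subset\kk$. Let $\lambda$ be a germ of $\Lambda$ at $b$, and choose $\xi\in\kk$ with $\xi(b)=\lambda(b)$. The time-one flow of $\xi$ is the translation by $\xi-\lambda$. It fixes $F_b$ pointwise, with differential $1+J$, where $J\in(U\otimes K_B)_b$ is the derivative of $\xi-\lambda$. We have $J^2=0$, and the stabilizer of $\Phi(p)$ is algebraic for any frame $p$ above $F_b$. So $J\in\ii_b$. After correcting $\xi$ by an element of $\ii_b$, we may assume $J=0$. The translation then preserves $\nabla$ and fixes a frame, so it is the identity. Thus $\xi=\lambda$.

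The real span $\Lambda_\RR\subset\kk$ has dimension $4$ and maps isomorphically onto each fibre of $U$. So $\zz=\Lambda_\RR\cap i\Lambda_\RR$ is a nonzero complex local system, and it defines a flat subbundle $\underline\zz\subset U$. It has rank one, since $U$ is not flat.

Let $(\lambda_1,\lambda_2)$ be a local flat basis of $\Lambda_\RR/\zz$, viewed as sections of $U/\underline\zz$. We may order it so that the holomorphic function $\tau=\lambda_2/\lambda_1$ has positive imaginary part. Putting $|\lambda_1|^2=1/\operatorname{Im}\tau$ defines a metric on $U/\underline\zz$, up to locally constant factors. Its curvature is $i\partial\bar\partial\log\operatorname{Im}\tau\leq0$. Hence $\deg K_B=\deg(U/\underline\zz)\leq0$. This contradiction completes the proof. \qed

\begin{thebibliography}{BHPV}
\small
\bibitem[Ar]{Ar} M. Artin, Some numerical criteria for contractability of curves on algebraic surfaces, \emph{Amer. J. Math.} 84 (1962).
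\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters, A. Van de Ven, \emph{Compact complex surfaces}, Springer, 2004.
\bibitem[BL]{BL} Y. Benoist, F. Labourie, Sur les espaces homog\`enes mod\`eles de vari\'et\'es compactes, \emph{Publ. Math. IH\'ES} 76 (1992).
\bibitem[BM]{BM} E. Bierstone, P. Milman, Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant, \emph{Invent. Math.} 128 (1997).
\bibitem[Bi]{Bi} E. Bishop, Conditions for the analyticity of certain sets, \emph{Michigan Math. J.} 11 (1964).
\bibitem[BD1]{BD1} I. Biswas, S. Dumitrescu, Holomorphic Riemannian metric and the fundamental group, \emph{Bull. Soc. Math. France} 147 (2019), 455--468; arXiv:1804.03014.
\bibitem[BD2]{BD2} I. Biswas, S. Dumitrescu, Holomorphic $G$-structures and foliated Cartan geometries on compact complex manifolds, arXiv:2107.00902.
\bibitem[BD3]{BD3} I. Biswas, S. Dumitrescu, Non-K\"ahler Calabi--Yau manifolds and holomorphic geometric structures, arXiv:2511.10139.
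\bibitem[Bo]{Bo} F. Bogomolov, Holomorphic tensors and vector bundles on projective varieties, \emph{Math. USSR Izv.} 13 (1979).
\bibitem[Ca]{Ca} F. Campana, Orbifoldes \`a premi\`ere classe de Chern nulle, arXiv:math/0402243.
\bibitem[D1]{D1} S. Dumitrescu, Structures g\'eom\'etriques holomorphes sur les vari\'et\'es complexes compactes, \emph{Ann. Sci. \'Ec. Norm. Sup.} 34 (2001), 557--571.
\bibitem[D2]{D2} S. Dumitrescu, M\'etriques riemanniennes holomorphes en petite dimension, \emph{Ann. Inst. Fourier} 51 (2001), 1663--1690.
\bibitem[D3]{D3} S. Dumitrescu, Homog\'en\'eit\'e locale pour les m\'etriques riemanniennes holomorphes en dimension $3$, \emph{Ann. Inst. Fourier} 57 (2007), 739--773.
\bibitem[DZ]{DZ} S. Dumitrescu, A. Zeghib, Global rigidity of holomorphic Riemannian metrics on compact complex $3$-manifolds, \emph{Math. Ann.} 345 (2009), 53--81.
\bibitem[Ep]{Ep} D. B. A. Epstein, Foliations with all leaves compact, \emph{Ann. Inst. Fourier} 26 (1976).
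\bibitem[Fa]{Fa} M. Faulk, On Yau's theorem for effective orbifolds, arXiv:1710.11561.
\bibitem[Gh]{Gh} \'E. Ghys, D\'eformations des structures complexes sur les espaces homog\`enes de $SL(2,\CC)$, \emph{J. Reine Angew. Math.} 468 (1995), 113--138.
\bibitem[GH]{GH} W. Goldman, M. Hirsch, Affine manifolds and orbits of algebraic groups, \emph{Trans. Amer. Math. Soc.} 295 (1986).
\bibitem[Gr]{Gr} M. Gromov, Rigid transformations groups, in \emph{G\'eom\'etrie diff\'erentielle}, Hermann, 1988, 65--139.
\bibitem[IKO]{IKO} M. Inoue, S. Kobayashi, T. Ochiai, Holomorphic affine connections on compact complex surfaces, \emph{J. Fac. Sci. Univ. Tokyo} 27 (1980), 247--264.
\bibitem[KO]{KO} T. Kobayashi, K. Ono, Note on Hirzebruch's proportionality principle, \emph{J. Fac. Sci. Univ. Tokyo} 37 (1990).
\bibitem[Mo]{Mo} Y. Morita, Homogeneous spaces of nonreductive type locally modelling no compact manifold, arXiv:1508.04862.
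\bibitem[Na]{Na} I. Nakamura, Complex parallelisable manifolds and their small deformations, \emph{J. Differential Geom.} 10 (1975).
\bibitem[No]{No} K. Nomizu, On local and global existence of Killing vector fields, \emph{Ann. of Math.} 72 (1960), 105--120.
\bibitem[Ro]{Ro} M. Rosenlicht, A remark on quotient spaces, \emph{An. Acad. Brasil. Ci\^enc.} 35 (1963).
\bibitem[Wa]{Wa} H.-C. Wang, Complex parallisable manifolds, \emph{Proc. Amer. Math. Soc.} 5 (1954), 771--776.
\end{thebibliography}

\noindent{\small Keywords: complex manifolds, holomorphic Riemannian metrics, rigid geometric structures, local Killing fields.

\noindent Mathematics Subject Classification: 53B21, 53C56, 53A55.}

\end{document}
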